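# Topological triviality of the normal bundle and non-existence of compact Clifford–Klein forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if a reductive homogeneous space $G/H$ has a compact quotient, then the normal bundle of its maximal compact subspace is stably trivial as a topological bundle. A parametrized version gives a cohomological obstruction that strictly contains those of Morita and Tholozan, and hence Kobayashi's rank inequality. By volume counting we show that $\mathbf H^{4,2}$ and $\mathbf H^{8,6}$ have no compact quotients, which answers a question of Kassel, Morita and Tholozan. We settle the existence problem for all complex and quaternionic indefinite Grassmannians. For irreducible symmetric spaces we reduce it to two infinite families and 24 further spaces.

## 1. Introduction

Let $G/H$ be a homogeneous space of reductive type, with $G$ linear. Let $K\supset K_H$ be compatible maximal compact subgroups, and write
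$$\mathfrak g=\mathfrak k\oplus\mathfrak p,\qquad \mathfrak h=\mathfrak k_H\oplus\mathfrak p_H,\qquad \mathfrak p=\mathfrak p_H\oplus\mathfrak m,\qquad d=\dim\mathfrak m,$$
with orthogonal sums. Put $Z=G/K$ and $X=K/K_H$. The vector bundle $\mathcal N=G\times_{K_H}\mathfrak m$ over $G/K_H$ restricts on $X$ to the normal bundle $N$ of $X$ in $G/H$.

A *compact quotient* is a compact space $\Gamma\backslash G/H$, where $\Gamma\subset G$ is discrete and acts properly on $G/H$. By Selberg's lemma we always take $\Gamma$ torsion-free. The quotient is *standard* if $\Gamma$ is a cocompact lattice in a reductive subgroup acting properly on $G/H$. Kobayashi conjectured that a space with a compact quotient has a standard one; see [KY].

We write $\mathbf H^{p,q}=\mathrm O(p,q+1)/(\mathrm O(p,q)\times \mathrm O(1))$. The group $\mathrm{Sp}(2n,\mathbb R)$ has rank $n$.

### Previous results

Suppose that $G/H$ has a compact quotient.

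* Morita [M1] and Tholozan [Th] proved Kobayashi's rank inequality
$$\operatorname{rank}G-\operatorname{rank}K\ \ge\ \operatorname{rank}H-\operatorname{rank}K_H. \tag{1}$$
Morita deduces it from the injectivity of $H^*(\mathfrak g,\mathfrak h)\to H^*(\mathfrak g,\mathfrak k_H)$.
* Tholozan [Th] proved the stronger statement that a certain class $\omega\in H^d(\mathfrak g,\mathfrak k)$ is nonzero. A related obstruction is in [M2].
* Kassel, Morita and Tholozan [KMT] proved that the sphere bundle of $N$ is fibre-homotopically trivial. For indefinite Grassmannians this gives divisibility conditions, which leave infinitely many cases open. For example, $\mathbf H^{p,q}$ and $\mathrm O(p,q+1)/(\mathrm O(p,1)\times\mathrm O(q))$ require $2^{\nu(q)}\mid p$, where $\nu(q)=\#\{1\le j\le q: j\equiv 0,1,2,4 \bmod 8\}$.

Whether $\mathbf H^{4,2}$ has a compact quotient is [KMT, Question 1.15]. Li [Li] recently excluded quotients by subgroups of $\mathrm G_{2(2)}$.

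### New results

**Theorem A.** *Let $\Gamma\backslash G/H$ be a compact quotient. Let $\Omega=\Gamma\backslash(G/K_H\times G/K_H)$, and let $\mathcal N_0,\mathcal N_1$ be the bundles on $\Omega$ induced by $\mathcal N$ on the two factors. For every continuous map $f$ from a closed smooth manifold to $\Omega$, the bundles $f^*\mathcal N_0$ and $f^*\mathcal N_1$ are stably isomorphic as topological Euclidean bundles.*

*In particular, $N$ is stably topologically trivial, and its rational Pontryagin classes vanish.*

This implies the stable form of the theorem of [KMT], from which their applications are deduced. Pontryagin classes are not fibre-homotopy invariants, so their vanishing is additional information.

Now let $G$ and $H$ be connected. Put $\mathcal A=H^*(\mathfrak g,\mathfrak k;\mathbb R)$ and $\mathcal B=H^*(\mathfrak g,\mathfrak k_H;\mathbb R)$. Integrating invariant forms along the fibres of $\pi:G/K_H\to Z$ gives a map $\pi_*:\mathcal B\to\mathcal A$. The invariant volume form of $G/H$ defines a class $\mathrm{vol}\in\mathcal B$, and Tholozan's class is $\omega=\pi_*\mathrm{vol}$. Let $I\subset\mathcal A$ be the ideal generated by the elements
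$$\pi_*(P\alpha)\,\pi_*(\beta)-\pi_*(\alpha)\,\pi_*(P\beta), \tag{2}$$
where $\alpha,\beta\in\mathcal B$ are homogeneous and $P\in\mathcal B$ is a Pontryagin class of $\mathcal N$.

**Theorem B.** *If $G/H$ has a compact quotient, then $\omega\notin I$.*

In particular $\omega\neq0$, so $\mathrm{vol}\ne0$ in $\mathcal B$. By Poincaré duality, $H^*(\mathfrak g,\mathfrak h)\to\mathcal B$ is then injective, and (1) follows from [M1]. The following applications go beyond these conditions and beyond [KMT].

**Corollary C.** *Let $p,q,q'\geq1$.*

1. *$\mathrm O(p,q+q')/(\mathrm O(p,q)\times\mathrm O(q'))$ has no compact quotient if $q,q'\ge2$.*
2. *$\mathrm U(p,q+q')/(\mathrm U(p,q)\times\mathrm U(q'))$ has a compact quotient if and only if $q=q'=1$ and $p$ is even.*
3. *$\mathrm{Sp}(p,q+q')/(\mathrm{Sp}(p,q)\times\mathrm{Sp}(q'))$ has no compact quotient.*
4. *$\mathrm{Sp}(8,\mathbb R)/\mathrm U(3,1)$ has no compact quotient.*

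The next theorem uses different methods and covers spaces for which $N$ is trivial.

**Theorem D.** *Let $q\ge2$.*

1. *If $q$ is even, $\mathbf H^{q+2,q}$ has no compact quotient.*
2. *If $p>(q+1)(3q+1)/(q-1)$, then $\mathrm O(p,q+1)/(\mathrm O(p,1)\times\mathrm O(q))$ has no compact quotient.*

The new cases of part 1 are $\mathbf H^{4,2}$ and $\mathbf H^{8,6}$. Their tangential homogeneous spaces do have compact quotients [KY]. So part 1 disproves the conjecture of Kobayashi–Yoshino and [KMT, Conjecture 1.14] that the two existence problems are equivalent.

**Theorem E.** *Suppose that an irreducible semisimple symmetric space has a compact quotient but no standard one. Then it is locally isomorphic to one of the following:*

* *(a) $\mathbf H^{p,q}$ with $q\ge2$, $p\ge q+3$ and $2^{\nu(q)}\mid p$;*
* *(b) $\mathrm{SU}(n,n)/\mathrm{SO}^*(2n)$ with $n\geq 3$ odd;*
* *(c) one of the 22 spaces $\mathrm O(p,q+1)/(\mathrm O(p,1)\times\mathrm O(q))$ with $q\geq2$, $2^{\nu(q)}\mid p$ and $8\le p\le (q+1)(3q+1)/(q-1)$;*
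* *(d) $\mathrm E_{6(2)}/\mathrm{Sp}(3,1)$ or $\mathrm E_6(\mathbb C)/\mathrm E_{6(-26)}$.*

We do not decide these remaining cases. Unlike [M1], we treat only quotients, and not possibly incomplete manifolds locally modelled on $G/H$.

**Sources of ideas.** Ferry and Weinberger [FW] combined nonpositive curvature with controlled topology to compare tangent bundles. For tangential spaces, Pontryagin classes of $N$ were used by Tojo [To], building on the work of Kobayashi and Yoshino. The counting in §4 is in the spirit of [PSW]. Section 5 uses decay of matrix coefficients, as Margulis did [Ma], and a variant of the natural flow of Connell, McReynolds and Wang [CMW].

## 2. Proof of Theorem A

A map $F:M\to M'$ to a metric space is a *$\delta$-equivalence* if there are a map $F':M'\to M$ and homotopies $h_t:\mathrm{id}\simeq F'F$ and $h'_t:\mathrm{id}\simeq FF'$ such that all paths $t\mapsto Fh_t(x)$ and $t\mapsto h'_t(x')$ have diameter less than $\delta$.

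**Theorem (Chapman–Ferry [CF]).** *Let $M'$ be a closed manifold of dimension at least $5$, with a metric. There is $\delta>0$ such that every $\delta$-equivalence to $M'$ from a closed manifold of the same dimension is homotopic to a homeomorphism.*

We also use the topological invariance of rational Pontryagin classes [No].

Let $o\in Z$ be the base point and $Y=H\cdot o$. The space $Z$ is a Hadamard manifold, and $Y$ is convex in it. The inverse of $v\mapsto e^vo$ is a $1$-Lipschitz diffeomorphism $Z\to\mathfrak p$. It identifies $Y$ with $\mathfrak p_H$, equivariantly under $K_H$.

**Lemma 2.1.** *For $a\in G$ and $z,y\in Z$ there is a unique $v=\Phi_a(z,y)\in\mathfrak p$ with $ae^{2v}y=z$. It depends continuously on $(a,z,y)$, and*
$$|\Phi_a(z,y)-\Phi_a(z',y')|\le \tfrac12\big(\operatorname{dist}(z,z')+\operatorname{dist}(y,y')\big).$$

*Proof.* Let $s_x$ be the geodesic symmetry at $x$. The element $e^{2v}$ acts as $s_{e^vo}s_o$. So the equation says that $e^vo$ is the midpoint of $a^{-1}z$ and $s_oy$. In a Hadamard manifold the midpoint is $\frac12$-Lipschitz in each endpoint. ∎

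**Lemma 2.2.** *There is a continuous map $\eta:G\to Y$ with $\eta(\gamma gh)=h^{-1}\eta(g)$ for $\gamma\in\Gamma$, $h\in H$. Put $\zeta(g)=g\,\eta(g)$.*

1. *There is $R_0$ such that $\operatorname{dist}(\zeta(g),\Gamma o)\le R_0$ for all $g$.*
2. *For every $R$ there is $C(R)$ with the following property. If $g\in G$, $y\in Y$ and $\operatorname{dist}(gy,\Gamma o)\le R$, then $\operatorname{dist}(y,\eta(g))\le C(R)$.*

*Proof.* The map $\Gamma\backslash G\to\Gamma\backslash G/H$ is a principal $H$-bundle. The associated bundle with contractible fibre $Y$ has a section, which is $\eta$. Since $\zeta(\gamma gh)=\gamma\zeta(g)$, cocompactness gives part 1.

For part 2, write $y=ho$. Choose $\gamma$ so that $g_1=\gamma^{-1}gh$ satisfies $\operatorname{dist}(g_1o,o)\le R$. Such elements $g_1$ form a compact set, and $\operatorname{dist}(y,\eta(g))=\operatorname{dist}(o,\eta(g_1))$. ∎

For $a,b\in G$ define
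$$F_{a,b}:\mathfrak p\times Y\to\mathfrak p\times Y,\qquad F_{a,b}(v,y)=\big(\Phi_b(\zeta(g),y),\ \eta(g)\big),\quad\text{where } g=ae^{2v}.$$

**Lemma 2.3.** *There are homotopies $h_t=h_t^{a,b}$ from the identity to $F_{b,a}F_{a,b}$, continuous in $(a,b)$, such that the paths $t\mapsto h_t(v,y)$ and $t\mapsto F_{a,b}h_t(v,y)$ have diameter bounded independently of $a,b,v,y$.*

*Proof.* Put
$$g=ae^{2v},\qquad v'=\Phi_b(\zeta(g),y),\qquad g'=be^{2v'},$$
so that $g'y=\zeta(g)$. Let $y_t$ be the geodesic in $Y$ from $y$ to $\eta(g')$. Define
$$v_t=\Phi_a(g'y_t,\eta(g)),\qquad h_t(v,y)=(v_t,y_t).$$
Since $g\eta(g)=g'y$, we have $v_0=v$. Since $g'y_1=\zeta(g')$, we have $h_1=F_{b,a}F_{a,b}$.

Apply Lemma 2.2 to $g'y=\zeta(g)$. It shows that the path $y_t$ has length at most $C_1=C(R_0)$. Lemma 2.1 then gives $|v_t-v|\le C_1$, which bounds the first path.

Put $g_t=ae^{2v_t}$. The point $g_t\eta(g)=g'y_t$ is within $C_1$ of $\zeta(g)$. So Lemma 2.2 gives
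$$\operatorname{dist}(\eta(g_t),\eta(g))\le C_2:=C(R_0+C_1),\qquad \operatorname{dist}(\zeta(g_t),\zeta(g))\le C_1+C_2.$$
We have $F_{a,b}h_t(v,y)=(\Phi_b(\zeta(g_t),y_t),\eta(g_t))$. Lemma 2.1 now bounds the second path. ∎

**Passing to bundles.** Let $\gamma\in\Gamma$ and $k,l\in K_H$. If $F_{a,b}(v,y)=(v',y')$, the definitions give
$$F_{\gamma ak,\gamma bl}\big(\mathrm{Ad}(k^{-1})v,\ l^{-1}y\big)=\big(\mathrm{Ad}(l^{-1})v',\ k^{-1}y'\big).$$
The homotopies have the corresponding equivariance.

For a $K_H$-module $U$, let $U_0,U_1$ be the associated bundles on $\Omega$ coming from the two factors. Identify $Y$ with $\mathfrak p_H$. Then the $F_{a,b}$ define a fibre-preserving map
$$F:\ \mathfrak p_0\oplus(\mathfrak p_H)_1\longrightarrow \mathfrak p_1\oplus(\mathfrak p_H)_0,$$
and the $F_{b,a}$ define a map $F'$ in the other direction. The bounds of Lemma 2.3 hold for the Euclidean fibre metrics, because $Y\to\mathfrak p_H$ is $1$-Lipschitz.

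**Compactifying and rescaling.** Let $f:W\to\Omega$ be given, with $W$ closed. Replacing $W$ by $W\times T^5$, we may assume $\dim W\ge5$. Pulling back by $f$ gives vector bundles $E,E'$ of equal rank and maps $F:E\to E'$, $F':E'\to E$.

The composites $F'F$ and $FF'$ are at bounded distance from the identity, so they are proper. Hence $F$ and $F'$ are proper. The homotopies move points a bounded distance, so they are proper too. All these maps therefore extend to the fibrewise one-point compactifications $S=S(E\oplus\mathbb R)$ and $S'=S(E'\oplus\mathbb R)$, which are closed manifolds.

Fix a Riemannian metric on $S'$. The inclusions of the fibres of $E'$ into $S'$ are uniformly Lipschitz. For $\varepsilon>0$ consider the maps $\varepsilon F$ and $F'(\varepsilon^{-1}\,\cdot)$, with homotopies $h_t^{a,b}$ and $\varepsilon h_t^{b,a}(\varepsilon^{-1}\,\cdot)$. By Lemma 2.3, $\varepsilon F:S\to S'$ is an $O(\varepsilon)$-equivalence. For small $\varepsilon$, the Chapman–Ferry theorem gives a homeomorphism $S\to S'$ commuting with the projections to $W$ up to homotopy.

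A homeomorphism preserves tangent microbundles. Stably, $TS$ and $TS'$ are the pullbacks of $TW\oplus E$ and $TW\oplus E'$. Pulling back along a section of $S\to W$ shows that $TW\oplus E$ and $TW\oplus E'$ are stably topologically isomorphic. Their difference in $KO(W)$ is $f^*\mathcal N_0-f^*\mathcal N_1$. This proves the first assertion.

For the second, take $W=X$ and $f(x)=\Gamma(x,eK_H)$. Then $f^*\mathcal N_0=N$, and $f^*\mathcal N_1$ is trivial. ∎

## 3. Proofs of Theorem B and Corollary C

The following lemma is due to Tholozan [Th]. We include the short proof.

**Lemma 3.1.** *If $G,H$ are connected and $\Gamma\backslash G/H$ is a compact quotient, the image of $\omega$ in $H^d(\Gamma\backslash Z;\mathbb R)$ is nonzero.*

*Proof.* The space $\Gamma\backslash G/K_H$ is homotopy equivalent to the closed oriented manifold $\Gamma\backslash G/H$. So $\mathrm{vol}$ spans its top nonzero real cohomology group. It also fibres over $\Gamma\backslash Z$, with fibre $X$ and connected structure group $K$. In the Serre spectral sequence the upper right corner survives. Hence fibre integration is injective on the top nonzero cohomology group. ∎

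*Proof of Theorem B.* By Thom's theorem, $H_*(\Omega;\mathbb Q)$ is spanned by images of fundamental classes of closed oriented smooth manifolds. So Theorem A shows that $\mathcal N_0$ and $\mathcal N_1$ have the same real Pontryagin classes.

Restrict to $\Gamma\backslash(G/K_H\times_ZG/K_H)\subset\Omega$, which fibres over $\Gamma\backslash Z$ with fibre $X\times X$. On this space the class
$$(\mathrm{pr}_0^*P-\mathrm{pr}_1^*P)\cdot\mathrm{pr}_0^*\alpha\cdot\mathrm{pr}_1^*\beta$$
vanishes. Up to sign, its fibre integral is the image of (2). Thus $I$ maps to zero in $H^*(\Gamma\backslash Z;\mathbb R)$, while $\omega$ does not. ∎

*Proof of Corollary C.* In parts 1–3, $X$ is the Grassmannian of $q'$-planes in $\mathbb F^{q+q'}$, for $\mathbb F=\mathbb R,\mathbb C,\mathbb H$. The bundle $N$ is the sum of $p$ copies of the real bundle $T$ underlying the tautological bundle. The rational class $p_1(T)$ is nonzero in the following cases.

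* $\mathbb F=\mathbb R$ and $q,q'\ge2$. Pull back to the Grassmannian of oriented planes in $\mathbb R^4$. This is a quadric surface in $\mathbb{CP}^3$, on which $p_1(T)=e(T)^2\ne0$.
* $\mathbb F=\mathbb C$ and $\max(q,q')\ge2$. Restrict to a standard $\mathbb{CP}^2$, where $T$ is stably plus or minus the Hopf bundle.
* $\mathbb F=\mathbb H$. Restrict to a standard $\mathbb{HP}^1$, where $T$ is stably the Hopf bundle.

Theorem A excludes these cases. If $\mathbb F=\mathbb C$ and $q=q'=1$, then $w_2(N)=0$ forces $p$ to be even, and standard quotients exist for even $p$ [KY].

For part 4, let $V$ be the tautological complex bundle of rank $4$ on $Z$, with Chern classes $c_i$ and Chern roots $v_j$. Then $\mathcal A$ is the cohomology of the Lagrangian Grassmannian:
$$\mathcal A=\mathbb R[c_1,\dots,c_4]/\big(c(V)c(V^*)=1\big).$$
In particular $\sum v_j^2=0$. We have $G/K_H=\mathbb P(V)$. Let $L$ be its tautological line bundle and $x=c_1(L)$. The module $\mathfrak p$ gives the bundle $S^2V$, and $\mathfrak p_H$ gives $L\otimes L^\perp$. Hence
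$$p_1(L\otimes L^\perp)=\sum_{j=1}^4(x+v_j)^2-4x^2=2c_1x.$$
So $p_1(\mathcal N)=a-2c_1x$ for some $a\in\mathcal A$. Since $\pi_*x^2=0$ and $\pi_*x^3=\pm1$, taking $\alpha=x^2$ and $\beta=x^3$ in (2) gives $c_1\in I$.

Modulo $c_1$, the relations give $c_2=c_4=c_3^2=0$. Thus $\mathcal A/I$ vanishes in degrees above $6$. Here $d=20-6=14$, so $\omega\in I$, and Theorem B applies. ∎

## 4. Proof of Theorem D(1)

In this section and the next, $n=q+1<p$ and $G=\mathrm{SO}_0(p,n)$. Write vectors as $(x,t,y)\in\mathbb R^n\times\mathbb R^{p-n}\times\mathbb R^n$, with quadratic form
$$Q=|t|^2+2\,x\cdot y.$$
Let $e_i$ and $f_i$ be the basis vectors for the coordinates $x_i$ and $y_i$. We take $K$ to preserve the Euclidean norm.

Let $a_\mu$ multiply $x_i$ by $e^{\mu_i}$ and $y_i$ by $e^{-\mu_i}$. Every $g\in G$ can be written $ka_{\mu(g)}l$ with $k,l\in K$ and $\mu_1(g)\ge\dots\ge\mu_n(g)\ge0$. Put $\sigma(g)=\sum_i\mu_i(g)$. The symbols $\lesssim$ and $\asymp$ hide positive constants independent of the group elements involved.

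Let $p=n+1$ with $n\ge3$ odd. Suppose that $\Gamma\subset G$ gives a compact quotient of $\mathbf H^{n+1,n-1}$. We show that the series
$$\sum_{\gamma\in\Gamma}e^{-\sigma(\gamma)-(n-1)\mu_n(\gamma)} \tag{3}$$
both diverges and converges.

**Divergence.** The shell $\Sigma=\{-2\le Q\le-1\}$ equals $\Gamma C$ for some compact $K$-invariant set $C\subset\Sigma$. The part of $\Sigma$ of norm at most $R$ has volume $\asymp R^{2n-1}$ for large $R$. Therefore
$$\int_\Sigma|v|^{1-2n}\,dv=\infty.$$
On $C$ we have $2x\cdot y\le-1$ and $y$ is bounded, so $|x|\ge c>0$. With $\mu=\mu(\gamma)$, the substitution $x_i'=e^{\mu_i}x_i$ gives
$$\int_{\gamma C}|v|^{1-2n}dv=\int_C|a_\mu v|^{1-2n}dv\lesssim e^{-\sigma(\gamma)}\int_{|x'|\ge ce^{\mu_n}}|x'|^{1-2n}dx'\asymp e^{-\sigma(\gamma)-(n-1)\mu_n(\gamma)}.$$
Summing over $\gamma$ shows that (3) diverges.

**Convergence.** By Kassel and Tholozan [KT, Theorem 1.10], $\Gamma$ is word hyperbolic and Anosov with respect to the stabilizer of an isotropic $n$-plane. We use three standard properties of such groups [GGKW, BPS]. Here $|\gamma|$ is word length.

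* $\mu_n(\gamma)\ge c|\gamma|-c'$ for some $c,c'>0$.
* There is a map $\xi$ from $\partial\Gamma$ to isotropic $n$-planes such that $\xi(z)\oplus\xi(z')$ has signature $(n,n)$ for $z\ne z'$.
* For $\gamma=ka_\mu l$ put $U(\gamma)=k\operatorname{span}(e_1,\dots,e_n)$. If $\gamma_j\to z\in\partial\Gamma$, then $U(\gamma_j)\to\xi(z)$.

Let $B=\{v:Q(v)\ge1,\ |v|^2\le n+10\}$. The box
$$|x_i|\le1/n,\qquad 2\le t\le3,\qquad |y_i|\le e^{-\mu_i}$$
lies in $B\cap a_\mu B$. Since $B$ is $K$-invariant,
$$\operatorname{vol}(B\cap\gamma B)\gtrsim e^{-\sigma(\gamma)}. \tag{4}$$

A *centre* of a geodesic triangle in $\Gamma$ is an element within a fixed hyperbolicity constant of all three sides.

**Lemma 4.1.** *There is $D$ such that, whenever $\gamma_1B\cap\gamma_2B\cap\gamma_3B\ne\emptyset$, every centre of a geodesic triangle with vertices $\gamma_1,\gamma_2,\gamma_3$ is within $D$ of a vertex.*

*Proof.* Suppose not. Translate the centres to $1$ and pass to a subsequence. We obtain triples $\gamma_{i,j}\to z_i$, with $z_1,z_2,z_3\in\partial\Gamma$ distinct, and vectors $v_j\in\bigcap_i\gamma_{i,j}B$. We have $|v_j|^2\ge Q(v_j)\ge1$, and we may assume $v_j/|v_j|\to v$.

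Let $\langle\, ,\rangle$ be the bilinear form of $Q$. For a unit vector $w\in U(\gamma_{i,j})$,
$$|\langle v_j,w\rangle|=|\langle\gamma_{i,j}^{-1}v_j,\gamma_{i,j}^{-1}w\rangle|\lesssim e^{-\mu_n(\gamma_{i,j})}\to0.$$
So all three spaces $\xi(z_i)$ lie in the hyperplane $v^\perp$, which must equal $\xi(z_1)\oplus\xi(z_2)$. The isotropic space $\xi(z_3)$ meets both summands trivially. It is therefore the graph of an invertible skew-symmetric $n\times n$ matrix. This is impossible because $n$ is odd. ∎

Fix $v\in B$ and $m\in\mathbb N$, and consider the elements $\gamma$ with $|\gamma|=m$ and $v\in\gamma B$. For two such elements $\gamma,\gamma'$, apply Lemma 4.1 to $(1,\gamma,\gamma')$. There is a uniform integer $D'$ such that either the Gromov product $(\gamma|\gamma')_1$ or the distance between $\gamma$ and $\gamma'$ is at most $D'$.

Hence those $\gamma$ whose geodesic words share a given prefix of length $D'+1$ form a set of diameter at most $D'$. The total number of these elements is thus bounded independently of $v$ and $m$. Integrating over $v\in B$ and using (4), we get
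$$\sum_{|\gamma|=m}e^{-\sigma(\gamma)}\lesssim1.$$
Since $\mu_n(\gamma)\ge c|\gamma|-c'$, the series (3) converges. This is a contradiction. ∎

## 5. Proof of Theorem D(2)

Compact factors of $H$ do not affect the problem. So take $H=\mathrm{SO}_0(p,1)$, embedded so that it contains $b_t=a_{(t,0,\dots,0)}$. Then $d=p(n-1)$. Suppose that $\Gamma\backslash G/H$ is a compact quotient. We first bound the growth of $\Gamma$, and then show that this growth is too small for Lemma 3.1 to hold.

**Lemma 5.1.** *There is a compact set $C\subset G$ with the following property. Let $\mu_1\ge\dots\ge\mu_n\ge0$, and let $k_1,\dots,k_n\in K$ be independent and Haar distributed. Then*
$$\operatorname{Prob}\big(k_1b_{\mu_1}\cdots k_nb_{\mu_n}\in Ca_\mu C\big)\gtrsim e^{-\sum_j(j-1)\mu_j}.$$

*Proof.* We add one factor $k_jb_{\mu_j}$ at a time. Suppose that the product of the previous factors is $cac'$, where $a=a_{(\mu_1,\dots,\mu_{j-1},0,\dots,0)}$ and $c,c'$ lie in a fixed compact set.

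Let $R$ be a small compact neighbourhood of $1$ in the pointwise stabilizer of $f_1,\dots,f_{j-1}$. On the Lie algebra of this stabilizer, $\operatorname{ad}\log a$ has no positive eigenvalue. So $aRa^{-1}$ is uniformly bounded. By Witt's theorem, $R[e_j]$ is a neighbourhood of $[e_j]$ in the set of null lines orthogonal to $f_1,\dots,f_{j-1}$. Near $[e_j]$, this set is a submanifold of codimension $j-1$ in the manifold of null lines.

The law of $c'k_j[e_1]$ has density bounded below. So with probability $\gtrsim e^{-(j-1)\mu_j}$, this line is within $e^{-\mu_j}$ of $R[e_j]$. Fix $w\in K$ such that $a'=wb_{\mu_j}w^{-1}$ equals $a_{(0,\dots,\mu_j,\dots,0)}$, with $\mu_j$ in position $j$, and $w[e_1]=[e_j]$. In the event just described,
$$c'k_j=r\,e^{u}\,w\,s,$$
where $r\in R$, the element $u\in\mathfrak g$ has $|u|\lesssim e^{-\mu_j}$, and $s$ is a bounded element fixing $[e_1]$.

The element $b_{\mu_j}^{-1}sb_{\mu_j}$ is bounded. So is $a'^{-1}e^ua'$, because $\|\mathrm{Ad}(a'^{-1})\|=e^{\mu_j}$. Hence
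$$cac'k_jb_{\mu_j}=c\,(ara^{-1})\cdot aa'\cdot(a'^{-1}e^ua')\,w\,(b_{\mu_j}^{-1}sb_{\mu_j})$$
has the required form. ∎

**Lemma 5.2.** *If $\delta>(p+2n-3)/2$, then $\sum_{\gamma\in\Gamma}e^{-\delta\sigma(\gamma)}<\infty$.*

*Proof.* Let $\rho$ be the representation of $G$ on $L^2(\Gamma\backslash G)$, and let $\Pi$ be the projection onto $K$-invariant vectors. Since $\Gamma\backslash G$ is a principal $H$-bundle, $\rho|_H$ is a multiple of the regular representation. Its matrix coefficients at $K_H$-invariant unit vectors are therefore bounded by the Harish-Chandra function of $H$ [CHH]. This gives
$$\|\Pi\rho(b_t)\Pi\|\lesssim(1+t)e^{-(p-1)t/2}\qquad(t\geq 0). \tag{5}$$

For a nonzero, nonnegative, $K$-bi-invariant $\varphi\in C_c(G)$, put
$$f_\varphi(\Gamma g)=\sum_\gamma\varphi(\gamma g),\qquad c_\varphi(g)=\langle\rho(g)f_\varphi,f_\varphi\rangle\ge0.$$
Fix $\varphi$. Choose $\psi$ of the same kind with $\rho(c)f_\varphi\le f_\psi$ for all $c\in C\cup C^{-1}$. Then $c_\varphi(a_\mu)\le c_\psi(g)$ for $g\in Ca_\mu C$.

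By (5), the expectation of $c_\psi(k_1b_{\mu_1}\cdots k_nb_{\mu_n})$ is $\lesssim\prod_j(1+\mu_j)e^{-(p-1)\mu_j/2}$. Lemma 5.1 now gives
$$c_\varphi(a_\mu)\lesssim\prod_j(1+\mu_j)\,e^{(j-(p+1)/2)\mu_j}.$$
In Cartan coordinates, Haar measure has density $\lesssim\prod_je^{(p+n-2j)\mu_j}$. The combined coefficient of $\mu_j$ in the exponent is $(p+2n-1)/2-j$, which is less than $\delta$. Thus $\int_Ge^{-\delta\sigma}c_\varphi<\infty$. Finally, unfolding gives
$$\int_Ge^{-\delta\sigma}c_\varphi=\sum_\gamma\iint\varphi(g)\varphi(g')e^{-\delta\sigma(g^{-1}\gamma g')}\,dg\,dg'\asymp\sum_\gamma e^{-\delta\sigma(\gamma)}.\qquad∎$$

**Contracting $d$-dimensional volume.** Normalize the metric of $Z$ by $\operatorname{dist}(o,a_\mu o)^2=\sum\mu_i^2$, and put
$$\Lambda(go)=\sum_i\log\cosh\mu_i(g).$$
This function is smooth: $e^\Lambda$ is the absolute determinant of the $Q$-orthogonal projection between the negative $n$-planes $go$ and $o$. Put $t_i=\tanh\mu_i\in[0,1)$. Then $|\nabla\Lambda|^2=\sum t_i^2\le n$.

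At a regular point, the Hessian of $\Lambda$ has eigenvalues $1-t_i^2$ along the maximal flat. In the direction of a positive root $\alpha$, its eigenvalue is $\alpha(t_1,\dots,t_n)\coth\alpha(\mu)$. This equals $1$ for the roots $\mu_i$, and $1\pm t_it_j$ for the roots $\mu_i\pm\mu_j$, which have multiplicity one. So all eigenvalues lie in $[0,2]$, and at most $n(n+1)/2$ are less than $1$. By continuity, every tangent $d$-plane $\tau$ satisfies
$$\operatorname{tr}_\tau\operatorname{Hess}\Lambda\ge d-n(n+1)/2.$$

The hypothesis on $p$ reads $p(n-2)>n(3n-2)$. It allows us to choose $\delta>(p+2n-3)/2$ with
$$\kappa:=\delta\big(d-n(n+1)/2-\delta n\big)>0.$$
By Lemma 5.2, the series $u(z)=\sum_\gamma e^{-\delta\Lambda(\gamma z)}$ converges locally in $C^2$ and defines a positive function on $\Gamma\backslash Z$. It satisfies $|\nabla\log u|\le\delta\sqrt n$ and
$$\operatorname{tr}_\tau\operatorname{Hess}\log u\le u^{-1}\operatorname{tr}_\tau\operatorname{Hess}u\le-\kappa.$$

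The gradient flow of $\log u$ is therefore complete, and in time $t\geq0$ it multiplies $d$-dimensional volumes by at most $e^{-\kappa t}$. So every class in $H_d(\Gamma\backslash Z;\mathbb R)$ is represented by cycles of arbitrarily small volume. The class $\omega$ is represented by an invariant form, which is bounded, so all its periods vanish. This contradicts Lemma 3.1. ∎

## 6. Proof of Theorem E

Existence of compact quotients depends only on $(\mathfrak g,\mathfrak h)$. Compact spaces, Riemannian spaces and group manifolds have standard quotients. So assume that $\mathfrak g$ is simple and that $H$ and $G/H$ are noncompact. We go through Berger's classification [Be], taking the existence of standard quotients from [KY].

The associated symmetric subalgebra is $\mathfrak h^a=\mathfrak k_H\oplus\mathfrak m$. The bundle $N\oplus(K\times_{K_H}\mathfrak p_H)$ is trivial. So stable topological triviality of $N$ is the same condition for $\mathfrak h$ and for $\mathfrak h^a$.

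### Four tests

We use two results of Kobayashi [K89, K92]. There is no compact quotient in either of these cases:

* **(CM)** $G$ and $H$ have the same real rank.
* **(K)** Some reductive subgroup $H'$ has Cartan projection contained in that of $H$, and $\dim\mathfrak p_{H'}>\dim\mathfrak p_H$.

Now suppose that $G/H$ has a compact quotient. Let $\mathfrak k_1$ be a semisimple ideal of $\mathfrak k$, with connected group $K_1$. For $u\in\mathfrak k_H$ put
$$\beta(u)=-\operatorname{tr}\big((\operatorname{ad}u)^2|_{\mathfrak p_H}\big)\ge0.$$
On $K_1/(K_1\cap H)_0$, the Chern–Weil class of $\beta$ is a multiple of the first Pontryagin class of the bundle associated with $\mathfrak p_H$. It vanishes by Theorem A. The kernel of the Chern–Weil map is the ideal generated by restrictions of $K_1$-invariant polynomials of positive degree [GHV, Ch. X]. Since $\mathfrak k_1$ has no linear invariants,
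$$\beta|_{\mathfrak k_1\cap\mathfrak h}\ \text{ extends to an invariant quadratic form on }\mathfrak k_1. \tag{6}$$
This has two consequences. Both also hold with $\mathfrak h^a$ in place of $\mathfrak h$.

**(T1)** *Suppose that $\operatorname{rank}\mathfrak k_H=\operatorname{rank}\mathfrak k$, and that the centralizer $\mathfrak c$ of $\mathfrak p_H$ in $\mathfrak k_H$ has rank one and lies in $[\mathfrak k,\mathfrak k]$. Then the ideal $\mathfrak k_1$ of $\mathfrak k$ generated by $\mathfrak c$ has rank one.*

Indeed, $\mathfrak k_1\cap\mathfrak h$ contains a Cartan subalgebra of $\mathfrak k_1$. So the extension in (6) is positive semidefinite. Its kernel is an ideal containing $\mathfrak c$, so the extension is zero. Hence $\mathfrak k_1\cap\mathfrak h\subset\mathfrak c$.

**(T2)** *If $\mathfrak h$ is absolutely simple and $\mathfrak k_1$ is simple, then $\mathfrak k_1\cap\mathfrak h$ is semisimple or abelian.*

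Indeed, on the ideal $\mathfrak k_1\cap\mathfrak h$ of $\mathfrak k_H$, both $\beta$ and the Killing form of $\mathfrak h$ are multiples of the Killing form of $\mathfrak g$. Their sum is the Killing form of $\mathfrak k_1\cap\mathfrak h$, which is therefore definite or zero.

### Complex $\mathfrak g$

If $\mathfrak h$ is complex, [KMT, Corollary 1.10] leaves only $\mathfrak{so}(8,\mathbb C)/\mathfrak{so}(7,\mathbb C)$, which has standard quotients.

If $\mathfrak h$ is a noncompact real form, [M2, Corollary 6.1 and Table 2] leaves $\mathfrak{sl}(2n+1,\mathbb R)$, $\mathfrak{sl}(n,\mathbb H)$, $\mathfrak{so}(2n-1,1)$ and $\mathfrak e_{6(-26)}$. The first is excluded by (CM). The next two are excluded by [KMT, Theorem 1.4], apart from the standard case $\mathfrak{so}(7,1)$. The last is in (d).

### Classical absolutely simple $\mathfrak g$

After (CM), the following pairs remain.

1. $\mathfrak{sl}(p+q,\mathbb R)/\mathfrak{so}(p,q)$ and $\mathfrak{sl}(p+q,\mathbb H)/\mathfrak{sp}(p,q)$. These are excluded by [M2, Table 1].

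2. $\mathfrak{sl}(2n,\mathbb R)/\mathfrak{sp}(2n,\mathbb R)$, its associate $\mathfrak{sl}(2n,\mathbb R)/(\mathfrak{sl}(n,\mathbb C)\oplus\mathfrak{so}(2))$, and $\mathfrak{sl}(n,\mathbb H)/\mathfrak{so}^*(2n)$. For $n\ge3$, the algebra $\mathfrak k$ is simple and $\mathfrak k_H=\mathfrak u(n)$, so (T2) excludes them. For $n=2$ they belong to item 6.

3. $\mathfrak{sp}(4n,\mathbb R)/\mathfrak{sp}(2n,\mathbb C)$, and $\mathfrak{so}(n,n)/\mathfrak{so}(n,\mathbb C)$ with $n\ge4$. These violate (1). The pair $\mathfrak{so}(3,3)/\mathfrak{so}(3,\mathbb C)$ belongs to item 1.

4. $\mathfrak{su}(n,n)/\mathfrak{so}^*(2n)$. For $n=2m$, apply (K) to $\mathrm{Sp}(m,m)$, which has the same Cartan projection; here $4m^2>2m(2m-1)$. Odd $n$ gives (b).

5. $\mathfrak{so}(2p,2q)/\mathfrak u(p,q)$, $\mathfrak{su}(2p,2q)/\mathfrak{sp}(p,q)$, $\mathfrak{sp}(2p+2q,\mathbb R)/\mathfrak u(p,q)$, $\mathfrak{so}^*(2p+2q)/\mathfrak u(p,q)$ and $\mathfrak{so}^*(2p+2q)/(\mathfrak{so}^*(2p)\oplus\mathfrak{so}^*(2q))$. Here [KMT, Theorem 1.4] leaves only standard cases and $\mathfrak{sp}(8,\mathbb R)/\mathfrak u(3,1)$. Corollary C(4) excludes the latter.

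6. The pairs of $\mathrm U(p,q;\mathbb F)/(\mathrm U(p_1,q_1;\mathbb F)\times\mathrm U(p_2,q_2;\mathbb F))$, where $p=p_1+p_2$ and $q=q_1+q_2$.

   Suppose that all $p_i,q_i$ are positive, and assume $p\geq q$. Put $r=\sum_i\min(p_i,q_i)$. Then (K) applies to $\mathrm U(p,r;\mathbb F)$, since $pr>p_1q_1+p_2q_2$.

   Otherwise the space is one of the Grassmannians of Corollary C. Apart from standard cases, there remain $\mathbf H^{p,q}$ and $\mathrm O(p,q+1)/(\mathrm O(p,1)\times\mathrm O(q))$, with $q\ge2$. Both require $2^{\nu(q)}\mid p$ by [KMT, Theorem 1.6].

   For the first family, $p\le q+2$ then leaves $(p,q)=(4,3),(8,7)$, which are standard, and $(4,2),(8,6)$, which Theorem D(1) excludes. This gives (a). For the second family, the cases with $p=4$ are standard, and Theorem D(2) leaves (c).

### Exceptional absolutely simple $\mathfrak g$

The table lists all pairs not excluded by (CM).

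| $\mathfrak g$ | $\mathfrak h$ excluded by (T1) | $\mathfrak h$ excluded by (T2) | other $\mathfrak h$ |
|---|---|---|---|
| $\mathfrak e_{6(6)}$ | $\mathfrak{su}^*(6)\oplus\mathfrak{su}(2)$, $\ \mathfrak f_{4(4)}{}^\dagger$ | $\mathfrak{sp}(8,\mathbb R)$ | $\mathfrak{sp}(2,2)$ |
| $\mathfrak e_{6(2)}$ | $\mathfrak{su}(4,2)\oplus\mathfrak{su}(2)$, $\ \mathfrak{so}^*(10)\oplus\mathfrak{so}(2)$ | | $\mathfrak{sp}(3,1)$ |
| $\mathfrak e_{6(-14)}$ | | | $\mathfrak f_{4(-20)}$ |
| $\mathfrak e_{6(-26)}$ | $\mathfrak{sp}(3,1)^\dagger$ | | $\mathfrak f_{4(-20)}$ |
| $\mathfrak e_{7(7)}$ | $\mathfrak{so}^*(12)\oplus\mathfrak{su}(2)$, $\ \mathfrak e_{6(2)}\oplus\mathfrak{so}(2)$ | $\mathfrak{su}(4,4)$ | $\mathfrak{su}^*(8)$ |
| $\mathfrak e_{7(-5)}$ | $\mathfrak e_{6(-14)}\oplus\mathfrak{so}(2)$ | $\mathfrak{su}(6,2)$ | |
| $\mathfrak e_{7(-25)}$ | $\mathfrak{su}(6,2)^\dagger$ | | $\mathfrak e_{6(-14)}\oplus\mathfrak{so}(2)$ |
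| $\mathfrak e_{8(8)}$ | $\mathfrak e_{7(-5)}\oplus\mathfrak{su}(2)$ | $\mathfrak{so}^*(16)$ | |
| $\mathfrak f_{4(4)}$ | $\mathfrak{sp}(2,1)\oplus\mathfrak{su}(2)$ | | |

A dagger means that the test is applied to $\mathfrak h^a$. This is $\mathfrak{su}^*(6)\oplus\mathfrak{su}(2)$ in type $E_6$, and $\mathfrak{so}^*(12)\oplus\mathfrak{su}(2)$ in type $E_7$.

In the (T1) column, $\mathfrak c$ is the summand $\mathfrak{su}(2)$ or $\mathfrak{so}(2)$. The algebra $\mathfrak k$ has a simple ideal of rank one only for $\mathfrak e_{6(2)}$, $\mathfrak e_{7(-5)}$ and $\mathfrak f_{4(4)}$. That ideal defines the quaternionic structure of $\mathfrak p$, so its nonzero elements act invertibly on $\mathfrak p$. It therefore cannot contain $\mathfrak c$.

In the (T2) column, take $\mathfrak k_1=\mathfrak{sp}(4),\mathfrak{su}(8),\mathfrak{so}(12),\mathfrak{so}(16)$ in order. Then $\mathfrak k_1\cap\mathfrak h$ is $\mathfrak u(4)$, $\mathfrak s(\mathfrak u(4)\oplus\mathfrak u(4))$, $\mathfrak u(6)$, $\mathfrak u(8)$. None is semisimple or abelian.

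Six pairs remain.

* $\mathfrak e_{6(6)}/\mathfrak{sp}(2,2)$ is excluded by [M2, Table 1].
* $\mathfrak e_{7(7)}/\mathfrak{su}^*(8)$ violates (1).
* For $\mathfrak e_{6(-26)}/\mathfrak f_{4(-20)}$, the bundle $K\times_{K_H}\mathfrak p_H$ is the tangent bundle of the Cayley plane. Its rational class $p_2$ is nonzero [BH, §19], so Theorem A applies.
* For $\mathfrak e_{6(-14)}/\mathfrak f_{4(-20)}$, this bundle pulls back to $\mathrm{Spin}(10)\times_{\mathrm{Spin}(9)}\mathbb R^{16}$ over $S^9$. Its clutching map is Clifford multiplication, which generates $\pi_8(\mathrm O)=\mathbb Z/2$ [ABS]. The $J$-homomorphism is injective on this group [Ad]. So Theorem A, or already [KMT], applies.
* For $\mathfrak e_{7(-25)}/(\mathfrak e_{6(-14)}\oplus\mathfrak{so}(2))$, take $\mathfrak k_1=\mathfrak e_6$. Under $\mathfrak k_1\cap\mathfrak h=\mathfrak{so}(10)\oplus\mathfrak u(1)$ we have $\mathfrak p=\mathbb C^{16}_1\oplus\mathbb C^{10}_{-2}\oplus\mathbb C_4$, with subscripts denoting $\mathfrak u(1)$-weights, and $\mathfrak p_H=\mathbb C^{16}_1$. The ratio of $\beta(u)$ to $-\operatorname{tr}((\operatorname{ad}u)^2|_{\mathfrak p})$ is $2/3$ on $\mathfrak{so}(10)$ and $16/72$ on $\mathfrak u(1)$. This contradicts (6).
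* $\mathfrak e_{6(2)}/\mathfrak{sp}(3,1)$ is in (d).

This proves Theorem E. ∎

## References

[Ad] J. F. Adams, *On the groups J(X), IV*, Topology 5 (1966).

[ABS] M. Atiyah, R. Bott, A. Shapiro, *Clifford modules*, Topology 3 (1964).

[Be] M. Berger, *Les espaces symétriques non compacts*, Ann. Sci. École Norm. Sup. 74 (1957).

[BH] A. Borel, F. Hirzebruch, *Characteristic classes and homogeneous spaces, I*, Amer. J. Math. 80 (1958).

[BPS] J. Bochi, R. Potrie, A. Sambarino, *Anosov representations and dominated splittings*, J. Eur. Math. Soc. 21 (2019).

[CF] T. A. Chapman, S. Ferry, *Approximating homotopy equivalences by homeomorphisms*, Amer. J. Math. 101 (1979).

[CHH] M. Cowling, U. Haagerup, R. Howe, *Almost $L^2$ matrix coefficients*, J. Reine Angew. Math. 387 (1988).

[CMW] C. Connell, D. B. McReynolds, S. Wang, *The natural flow and the critical exponent*, arXiv:2302.12665.

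[FW] S. Ferry, S. Weinberger, *Curvature, tangentiality, and controlled topology*, Invent. Math. 105 (1991).

[GGKW] F. Guéritaud, O. Guichard, F. Kassel, A. Wienhard, *Anosov representations and proper actions*, Geom. Topol. 21 (2017).

[GHV] W. Greub, S. Halperin, R. Vanstone, *Connections, Curvature, and Cohomology, III*, Academic Press, 1976.

[KMT] F. Kassel, Y. Morita, N. Tholozan, *Compact quotients of homogeneous spaces and homotopy theory of sphere bundles*, arXiv:2601.05857.

[KT] F. Kassel, N. Tholozan, *Sharpness of proper and cocompact actions on reductive homogeneous spaces*, arXiv:2410.08179.

[K89] T. Kobayashi, *Proper action on a homogeneous space of reductive type*, Math. Ann. 285 (1989).

[K92] T. Kobayashi, *A necessary condition for the existence of compact Clifford–Klein forms of homogeneous spaces of reductive type*, Duke Math. J. 67 (1992).

[KY] T. Kobayashi, T. Yoshino, *Compact Clifford–Klein forms of symmetric spaces—revisited*, Pure Appl. Math. Q. 1 (2005).

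[Li] K. Li, *A topological obstruction for Anosov representations into PO(p,q)*, arXiv:2610.20197.

[Ma] G. Margulis, *Existence of compact quotients of homogeneous spaces, measurably proper actions, and decay of matrix coefficients*, Bull. Soc. Math. France 125 (1997).

[M1] Y. Morita, *Proof of Kobayashi's rank conjecture on Clifford–Klein forms*, arXiv, May 2017.

[M2] Y. Morita, *A cohomological obstruction to the existence of compact Clifford–Klein forms*, Selecta Math. 23 (2017); arXiv:1601.07359.

[No] S. P. Novikov, *Topological invariance of rational classes of Pontrjagin*, Dokl. Akad. Nauk SSSR 163 (1965).

[PSW] M. B. Pozzetti, A. Sambarino, A. Wienhard, *Conformality for a robust class of non-conformal attractors*, J. Reine Angew. Math. 774 (2021).

[Th] N. Tholozan, *Volume and non-existence of compact Clifford–Klein forms*, arXiv:1511.09448.

[To] K. Tojo, *Obstructions to the existence of compact Clifford–Klein forms for tangential symmetric spaces*, preprint, 2021.
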